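\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bk}{\mathbf k}
\newcommand{\ep}{\epsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ud}{\,\mathrm d}

\begin{document}
\title{Edgeworth expansions of extreme eigenvalue distributions for $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\beta>0$ and every smooth one-cut regular potential, we prove that the joint distribution of the extreme eigenvalues of a $\beta$-ensemble has a complete asymptotic expansion, both at the soft edge and at the hard edge. Every correction term is a differential operator with polynomial coefficients applied to the limit law. For the Gaussian and Laguerre ensembles, a shift of the dimension removes all odd orders. This proves Bornemann's conjectured soft edge expansions for $\beta=1,2,4$, to all orders and uniformly in the Laguerre parameter. For analytic potentials with several cuts, the soft edge expansion holds with bounded coefficients that depend on the dimension.
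\end{abstract}

\tableofcontents

\section{Introduction}
The terms of the classical Edgeworth series are combinations of derivatives of the normal law. We show that the limit laws at the edges of a random matrix spectrum behave in the same way, once polynomial coefficients are allowed. Fix $\beta>0$ and put $\theta=\beta/2$. The Gaussian-type and Laguerre-type $\beta$-ensembles have densities proportional to
\begin{align}
&|\Delta(\lambda)|^\beta\prod_{j=1}^n e^{-n\theta V(\lambda_j)}, &&\lambda\in\mathbb R^n,\label{G}\\
&|\Delta(\lambda)|^\beta\prod_{j=1}^n \lambda_j^\alpha e^{-n\theta Q(\lambda_j)}, &&\lambda\in(0,\infty)^n,\quad \alpha>-1,\label{L}
\end{align}
where $\Delta$ is the Vandermonde determinant. Their edge limits were constructed in \cite{RRV,RR} and shown to be universal in \cite{BFG,BEY,KRV,RW}.

Corrections to these limits have mostly been studied for $\beta=2$. Choup \cite{Choup} found the first one at the soft edge, and convergence rates were obtained in \cite{EK,JM}, in the latter also for $\beta=1$. Bornemann \cite{B1,B3} expanded the Gaussian and Laguerre unitary ensembles to ten terms. He verified by computer algebra that the $j$th term is a linear form in the first $2j$ derivatives of the limit law. He conjectured that this holds for all $j$, uniformly in the Laguerre parameter, and also for $\beta=1,4$. Liu, Mao and Zhang \cite{LMZ} proved by Riemann--Hilbert analysis that complete expansions exist at both edges when $\beta=2$ and the potential is a one-cut regular polynomial. They obtained the linear form for the first correction.

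For other $\beta$, Forrester and Trinh identified the optimal scaling of the soft edge density when $\beta$ is even \cite{FTs}, and the optimal hard edge scaling for special parameter values \cite{FTh}. For the Jacobi ensemble with even $\beta$, Forrester, Rahman and Shen \cite{FRS} recently obtained hard edge expansions in even powers, and they conjectured the first correction for all $\beta$.

We prove the existence of the expansion and the linear form of all its terms, for all $\beta>0$ and for general potentials. The linear form beyond the orders just mentioned is new even for $\beta=2$.

\section{Statement of main results}
Fix $r\ge1$ and let $\bk=(k_1,\dots,k_r)$ be positive integers. At the soft edge, $\lambda_k$ is the $k$th largest point ($-\infty$ if $k>n$), $t\in\mathbb R^r$ and $D_i=\partial_{t_i}$. At the hard edge, $\lambda_k$ is the $k$th smallest point ($+\infty$ if $k>n$), $t\in(0,\infty)^r$ and $D_i=t_i\partial_{t_i}$.

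Let $\cD_j$ be the set of operators of order at most $j$ in the algebra without unit generated by the $t_i^lD_i$, $l\ge0$. For $r=1$ these are the operators $\sum_{l=1}^jp_l(t)D^l$ with polynomials $p_l$. Let $\Omega$ be any compact set of points $t$ with distinct coordinates.

\subsection{Edgeworth expansions at the soft edge}
Let $\mu$ be the equilibrium measure of $V$, that is, the probability measure minimizing $\int V\ud\mu-\iint\log|x-y|\ud\mu\ud\mu$. Let
\[
U(x)=V(x)-2\int\log|x-y|\ud\mu(y)+\mathrm{const}
\]
be normalized to vanish on the support of $\mu$.

\begin{assumption}\label{AV}
$V$ is continuous and $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. The measure $\mu$ has density $\sqrt{(b-x)(x-a)}\,h(x)$ on $[a,b]$. Near $[a,b]$, both $V$ and $h$ are $C^\infty$ and $h>0$. Finally, $U>0$ outside $[a,b]$.
\end{assumption}

Define $\kappa$ by $\mu'(x)\sim\pi^{-1}\kappa^{3/2}\sqrt{b-x}$ as $x\uparrow b$, and put
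\[
F_{n,\bk}(t)=\PP\bigl(\kappa n^{2/3}(\lambda_{k_i}-b)\le t_i,\ 1\le i\le r\bigr).
\]
Let $F_\bk$ be the corresponding distribution function of the Airy$_\beta$ process of \cite{RRV}. Thus $F_1$ is the Tracy--Widom law with parameter $\beta$.

\begin{theorem}\label{soft}
Under Assumption \ref{AV}, $F_\bk$ is smooth near $\Omega$, and there are $P_j\in\cD_j$, independent of $\bk$, such that for every $m\ge0$
\begin{equation}\label{softexp}
F_{n,\bk}=F_\bk+\sum_{j=1}^m n^{-j/3}P_jF_\bk+O\bigl(n^{-(m+1)/3}\bigr).
\end{equation}
The estimate is uniform in $\bk$ and $t\in\Omega$, and may be differentiated any number of times. For $r=1$, the undifferentiated estimate is uniform on every half-line $[t_0,\infty)$, and on $\mathbb R$ if $k=1$. If $\beta=2$, the terms with odd $j$ vanish.
\end{theorem}

For $r=1$ the operator $P_1$ is a constant multiple of $\partial_t$. Moving the centering by $O(1/n)$ therefore gives the convergence rate $n^{-2/3}$ for every $\beta$ and $V$. For general $V$ we do not obtain the exponential weight that appears in the remainder in \cite{LMZ}. Under the hypotheses of that paper, its bound applies to our coefficients, since they are unique.

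More can be said for the classical ensembles. For real $p>n-1$, let $L(n,p)$ be the ensemble with density proportional to $|\Delta(\lambda)|^\beta\prod\lambda_j^{\theta(p-n+1)-1}e^{-\theta\lambda_j}$. Following \cite{B1,FTs}, write $n'=n+\frac12-\frac1\beta$, define $p'$ in the same way, and set
\begin{equation}\label{scal}
e=\bigl(\sqrt{n'}+\sqrt{p'}\bigr)^2,\qquad
\ep=\Bigl(\frac1{\sqrt{n'}}+\frac1{\sqrt{p'}}\Bigr)^{2/3},\qquad
\sigma=\sqrt{e\ep},\qquad \tau=\frac{4\sqrt{n'p'}}{e}.
\end{equation}
The value $p=\infty$ stands for the Gaussian weight $\exp(-\theta x^2/2)$, with $e=2\sqrt{n'}$, $\sigma=n'^{-1/6}$, $\ep=n'^{-1/3}$ and $\tau=0$.

\begin{theorem}\label{classical}
There are polynomials $p_{jl}\in\mathbb Q[t,\tau,1/\beta]$ such that, for all $m,K\ge0$ and $t_0\in\mathbb R$,
\begin{equation}\label{clexp}
\PP(\lambda_k\le e+\sigma t)=F_k(t)+\sum_{j=1}^m\ep^{2j}\sum_{l=1}^{2j}p_{jl}\,F_k^{(l)}(t)
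+O\bigl(\ep^{2m+2}k^{-K}\exp(-Kt)\bigr)
\end{equation}
as $n\to\infty$, uniformly in $n-1<p\le\infty$, $k\ge1$ and $t\ge t_0$. The expansion may be differentiated any number of times in $t$. One has
\begin{equation}\label{first}
p_{11}=\frac{1-2\tau}{20}\,t^2,\qquad p_{12}=\frac{\tau-3}{20\beta}.
\end{equation}
\end{theorem}

The rate $\ep^2\asymp n^{-2/3}$ is exact. Indeed, if the first correction vanished, then $F_k'$ would have the form $C\exp(ct^3)$, which is not a probability density.

Theorem \ref{classical} contains the expansions conjectured in \cite{B1,B3}, where the expansion parameter is $\ep^2/4$. If $N$ is the number of points above $e+\sigma t$, then
\[
\E(1-z)^N=1-\sum_{k\ge1}z(1-z)^{k-1}\,\PP(\lambda_k>e+\sigma t).
\]
So \eqref{clexp} holds for this generating function and for its $z$-derivatives, uniformly in $z\in[0,1]$ and with the same polynomials. Moreover, the symplectic ensemble consists of every second point of an orthogonal one \cite{FR1}. Since the $p_{jl}$ do not depend on $k$, the same polynomials serve for $\beta=1$ and $\beta=4$ in the normalization of \cite{B3}, as predicted there.

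The one-cut hypothesis can be dropped if the coefficients may depend on $n$.

\begin{theorem}\label{multi}
Let $V$ be real analytic with $V(x)/\log|x|\to\infty$. Suppose that $\mu$ is supported on finitely many intervals, that its density is positive inside them and vanishes like a square root at each endpoint, and that $U>0$ elsewhere. Let $b$ be the largest endpoint. Then \eqref{softexp} holds, with the same uniformity, with operators $P_{j,n}$ that stay in a bounded subset of a finite-dimensional subspace of $\cD_j$.
\end{theorem}

\subsection{Edgeworth expansions at the hard edge}
\begin{assumption}\label{AQ}
$Q$ satisfies Assumption \ref{AV} on $[0,\infty)$, except that $a=0$ and the equilibrium density is $\frac1{2\pi}\sqrt{(b-x)/x}\,h(x)$.
\end{assumption}

Put $\kappa=b\,h(0)^2$ and $F_{n,\bk}(t)=\PP(\kappa n^2\lambda_{k_i}\le t_i,\ 1\le i\le r)$. At this edge, $F_\bk$ denotes the limit of $F_{n,\bk}$ for $Q(x)=x$, which exists by \cite{RR}.

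\begin{theorem}\label{hard}
Under Assumption \ref{AQ}, $F_\bk$ is smooth near $\Omega$, and there are $P_j\in\cD_j$, independent of $\bk$, such that for every $m\ge0$
\[
F_{n,\bk}=F_\bk+\sum_{j=1}^mn^{-j}P_jF_\bk+O(n^{-m-1}).
\]
The estimate is uniform in $\bk$ and $t\in\Omega$, and for $r=1$ on every interval $(0,T]$. It is preserved by all products of the $D_i$.

If $Q(x)=x$ and $\kappa n^2$ is replaced by $4nN$, where $N=n+\alpha/\beta$, the same holds with an expansion in even powers of $1/N$. For $r=1$, the coefficient of $N^{-2}$ is
\begin{equation}\label{firsthard}
-\frac{t^2}{6\beta}F_k''-\Bigl(\frac{t^2}{48}+\frac{\alpha(\alpha+2-\beta)\,t}{6\beta^2}\Bigr)F_k'.
\end{equation}
\end{theorem}

There is no correlation kernel for general $\beta$. The following statement takes the place of the kernel expansions in \cite{LMZ}.

\begin{corollary}\label{corr}
In Theorems \ref{soft}, \ref{multi} and \ref{hard}, the rescaled $r$-point correlation function has a complete expansion in the same powers of $n$, uniformly on $\Omega$. Each coefficient is a differential operator with polynomial coefficients applied to the limiting correlation function.
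\end{corollary}

\paragraph{About the proof and organization of the paper}
We compare each Laguerre ensemble with the next smaller one. The two are joined by a rank-one perturbation, along which the distribution function satisfies an exact differential system (Proposition \ref{rank}). This is a finite-$n$ counterpart of the equation of Bloemendal and Vir\'ag \cite{BV}; related equations are discussed in \cite{Rum}. Solving the system perturbatively expresses one step in the dimension by differential operators, and summing the steps gives the expansion. A symmetry of the system removes the odd orders.

General potentials are then reached by interpolation and loop equations, in the manner of \cite{Joh,BG,BFG}. All of this is done in the sense of distributions, and a bound on derivatives converts the result into pointwise estimates. Section \ref{sec:prel} collects the tools, Section \ref{sec:an} carries out the analysis, and Section \ref{sec:proof} proves the main results.

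\paragraph{Notation}
We write $\langle t\rangle=1+|t|$, $\psi^{[1]}(x,y)=(\psi(x)-\psi(y))/(x-y)$ and $\nu=\sum_j\delta_{\lambda_j}-n\mu$. The indicator of $\{\lambda_{k_i}\le x_i,\ 1\le i\le r\}$ is $\one$. The integer $n$ is large. Constants never depend on $n$, $\bk$, $p$ or the interpolation parameter $s$ used below. We write $V$ for $Q$ when both edges are treated together.

\section{Preliminaries}\label{sec:prel}
\subsection{Weak expansions}
Let $\ep\asymp n^{-1/3}$ at the soft edge and $\ep\asymp n^{-1}$ at the hard edge. Let $\cR_M$ consist of the families of distributions which, on some window $|t|<cn^{1/5}$, have the form
\[
\sum_{|\gamma|\le C}\ep^{\max(M,|\gamma|-3)}D^\gamma g_\gamma,\qquad |g_\gamma(t)|\le C\langle t\rangle^C .
\]
Then $\ep^j\cD_j\cR_M\subset\cR_{M+j}$. A formal series $T=\sum_{j\ge1}\ep^jT_j$ with $T_j\in\cD_j$ is called \emph{admissible}. The series $1+T$ form a group. We write $F\sim TG$, or $F\sim(1+T)G$, if for every $M$ the two sides differ by an element of $\cR_M$ when the series is cut off before $\ep^M$.

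Consider a substitution $t_i\mapsto t_i+\delta_0+\delta_1t_i$, where $\delta_0,\delta_1=O(\ep)$ have expansions in $\ep$ and $\delta_0=0$ at the hard edge. On bounded functions it acts as a series $1+T$. Indeed, the integral remainder in Taylor's formula of order $M$ is a sum of terms $(|\delta_0|+|\delta_1|)^MD^\gamma g_\gamma$ with $|\gamma|\le M$.

\begin{lemma}\label{upgrade}
Let $0\le F_n,F\le1$ and $F_n\sim(1+\sum\ep^jP_j)F$, where the $P_j$ may depend boundedly on $n$. Suppose that for every $\gamma$
\begin{equation}\label{apriori}
|D^\gamma F_n(t)|\le C\langle t\rangle^C\ep^{-0.9|\gamma|}\qquad\text{for $t$ near $\Omega$, }|t|=O(n^{1/6}).
\end{equation}
Then $F$ is smooth, $|D^\gamma F|\le C\langle t\rangle^C$ on $\Omega$, and
\begin{equation}\label{strong}
\Bigl|D^\gamma\Bigl(F_n-F-\sum_{1\le j<M}\ep^jP_jF\Bigr)\Bigr|\le C\langle t\rangle^C\ep^M,\qquad t\in\Omega,\ |t|\le n^{1/6}.
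\end{equation}
For $r=1$, one may take $\Omega$ to be the whole line or half-line.
\end{lemma}
\begin{proof}
At the hard edge use the variables $\log t_i$. Multiply by a bump function of fixed size centered at $t$, and take the Fourier transform, with variable $\eta$. Up to factors $C\langle t\rangle^C$, an element of $\cR_M$ has transform at most $\langle\eta\rangle^3(\ep\langle\eta\rangle)^M$ when $\ep\langle\eta\rangle\le1$. By \eqref{apriori}, the functions $F_n$ and $\ep^jPF_n$, $P\in\cD_j$, have transforms at most $(\ep^{0.9}|\eta|)^{-K}$ for every $K$.

Given a large $\eta$, choose $n$ with $|\eta|\asymp\ep^{-0.95}$ and use the inverse expansion of $F$ in terms of $F_n$. The transform of $F$ is then at most $C\langle t\rangle^C|\eta|^{-K}$ for every $K$. (If $|t|>n^{1/6}$, this bound is trivial.) This proves the claim about $F$.

Now split the transform of the remainder of order $M'$ at $|\eta|=\ep^{-0.95}$. The low frequencies contribute $O(\ep^{M'/20-|\gamma|-r-3})$ to its $\gamma$th derivative. The high frequencies contribute less than any power of $\ep$. Take $M'$ large, and move the terms of orders $M,\dots,M'-1$ into the error.
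\end{proof}

\subsection{Concentration and integration by parts}
The next estimate is standard. We include a proof because we need it uniformly in the potential.

\begin{lemma}\label{conc}
Consider an ensemble of Theorem \ref{soft}, \ref{multi} or \ref{hard}, possibly restricted to a compact neighborhood of the support, and multiplied by $\exp(-\sum W(\lambda_j))$ with $|W|\le n^{1/10}$. With probability $1-O(\exp(-cn))$, all points lie in any prescribed neighborhood of the support, and
\begin{equation}\label{energy}
|\nu(g)|\le n^{7/12}\|\nabla g\|_{L^2(\mathbb C)}+n^{-2}\|\nabla g\|_\infty\qquad\text{for all }g\in C^1_c(\mathbb C).
\end{equation}
This is uniform over convex combinations of two potentials with the same support.
\end{lemma}
\begin{proof}
Spread each atom of $\nu$ uniformly over a circle of radius $n^{-3}$. Let $\mathcal E\ge0$ be the logarithmic energy of the resulting neutral measure. The function $u(x)=\int\log|x-y|\ud\mu(y)$ is $\frac13$-H\"older on $\mathbb C$, since $\mu'\in L^{3/2}$. With $I=\mu(V-u)$, subharmonicity of the logarithm gives
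\[
-\sum_{i\ne j}\log|\lambda_i-\lambda_j|+n\sum_j V(\lambda_j)\ge n^2I+\mathcal E+n\sum_j U(\lambda_j)-Cn\log n .
\]
Jensen's inequality with respect to $\mu^{\otimes n}$ bounds the partition function below by $\exp(-\theta n^2I-Cn^{11/10})$. Hence $\mathcal E+n\sum U(\lambda_j)\le n^{7/6}$ outside an event of probability $\exp(-cn^{7/6})$. Green's formula and the Cauchy--Schwarz inequality give \eqref{energy}.

Away from the support, $U\ge c\log(2+|x|)$. On the good event, truncation of the logarithm therefore gives, for sums over any $n-1$ of the points,
\[
\sum_j\log|x-\lambda_j|\le nu(x)+o(n)\log(2+|x|),\qquad \sum_ju(\lambda_j)\ge n\mu(u)-o(n).
\]
By Jensen's inequality with respect to $\mu$, the conditional density of the remaining point is at most $\exp(-n\theta U(x)+o(n)\log(2+|x|))$, times $x^\alpha$ in the case \eqref{L}. This confines the points.
\end{proof}

For a density proportional to $|\Delta(\lambda)|^\beta\exp(-\sum v(\lambda_j))$ and a smooth compactly supported $\psi$, with $\psi(0)=0$ at a hard edge, put
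\[
X_\psi=\sum_j\psi(\lambda_j)\partial_{\lambda_j},\quad L_\psi=\sum_i\psi(x_i)\partial_{x_i},\quad
I_\psi=\theta\sum_{i\ne j}\psi^{[1]}(\lambda_i,\lambda_j)+\sum_j(\psi'-v'\psi)(\lambda_j).
\]
The flow of $\psi$ preserves the order of the points. Changing variables along it gives, for smooth symmetric $Y$,
\begin{equation}\label{ibp}
\E[(X_\psi+I_\psi)Y]=0,\qquad L_\psi\E[\one Y]=\E[\one(X_\psi+I_\psi)Y].
\end{equation}

\subsection{An exact system for rank-one perturbations}
\begin{proposition}\label{rank}
Let $(\fa,\fb)=(n,p)$, or let $(\fa,\fb)=(p,n)$ and $p>n$. There are random configurations $\lambda(\ell)$, $\ell>0$, with the following properties.
\begin{itemize}
\item[\rm(a)] $\lambda(1)$ has law $L(n,p)$. The nonzero points of $\lambda(0+)$ form the Laguerre ensemble in which $\fa$ is lowered by one.
\item[\rm(b)] If $\fa=n$, then as $\ell\to\infty$ one point tends to infinity and the others tend to $L(n-1,p-1)$.
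\item[\rm(c)] Let $F(x,\ell)$ be the mean of $\one$ for $\lambda(\ell)$. There are nonnegative measures $G_i$ on $(0,\infty)^{r+1}$ such that
\begin{equation}\label{system}
\ell\partial_\ell F=-\sum_iG_i,\qquad
x_i\partial_{x_i}F=\Bigl[\fa+(\ell-1)\bigl(\fb+\theta^{-1}\ell\partial_\ell\bigr)-(1-\ell^{-1})x_i\Bigr]G_i.
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
We use the Dixon--Anderson density and its companion \cite{FR2}. Let $z_1>z_2>\cdots$ be finitely many points, and let $g_j$ be independent gamma variables with shapes $s_j$ and rate $\theta$. The zeros $y_i$ of $\sum g_j/(y-z_j)$ interlace the $z_j$ and have density
\[
C\,|\Delta(y)|\prod_{j<l}(z_j-z_l)^{1-s_j-s_l}\prod_{i,j}|y_i-z_j|^{s_j-1},
\]
where $C$ does not depend on $z$. The solutions of $\sum g_j/(y-z_j)=1$ have a density of the same form, multiplied by $\exp(-\theta(\sum y_i-\sum z_j))$.

Take interlacing $(\lambda,\zeta)$ with density proportional to
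\[
|\Delta(\lambda)\Delta(\zeta)|\prod_{i,j}|\lambda_i-\zeta_j|^{\theta-1}\exp\Bigl(-\theta\sum_i\lambda_i\Bigr)\times
\begin{cases}\prod_{i=1}^n\lambda_i^{\theta(p-n+1)-1},&\fa=n,\\ \prod_{j=1}^n\zeta_j^{\theta(p-n)-1},&\fa=p.\end{cases}
\]
In the first case $\zeta$ has $n-1$ points, and we adjoin to it the point $0$ with shape $\theta(p-n+1)$. In the second case we adjoin to $\lambda$ the point $0$ with shape $\theta(p-n)$. All other points have shape $\theta$. Define $q_i$ and $g_j$ by partial fractions, so that
\begin{equation}\label{pf}
\Bigl(\sum_i\frac{q_i}{z-\lambda_i}\Bigr)\Bigl(1-\sum_j\frac{g_j}{z-\zeta_j}\Bigr)=\frac1z .
\end{equation}
By the first density formula, $\lambda$ has law $L(n,p)$, and $q$ is an independent Dirichlet vector of total shape $\theta\fa$. By the second, $\zeta$ is the ensemble with $\fa$ lowered by one, and $g$ is an independent gamma vector of total shape $\theta\fb$.

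Define $\lambda(\ell)$ and $q(\ell)$ by \eqref{pf}, keeping $\zeta$ fixed and replacing $g$ by $\ell g$. This gives (a). As $\ell\to\infty$, the bounded points tend to the zeros of $\sum g_j/(z-\zeta_j)$. So (b) follows from the second case of the construction, applied to $L(n-1,p)$.

Taking residues in \eqref{pf} gives $\ell\partial_\ell\lambda_i=\lambda_iq_i$. The first equation in \eqref{system} follows, with $G_i=x_i\partial_{x_i}\E_\ell[q_{k_i}\one]\ge0$, and $G_i=0$ if $k_i>n$. Expanding \eqref{pf} at infinity gives $u:=\sum g_j=\sum q_i\lambda_i$. The law at $\ell$ has density $\Phi(u)=\ell^{-\theta\fb}\exp(\theta(1-\ell^{-1})u)$ with respect to the law at $1$. Hence
\[
\E_\ell[uY]=\ell\bigl(\fb+\theta^{-1}\ell\partial_\ell\bigr)\E_\ell Y .
\]
Write $q$ as a normalized gamma vector and integrate by parts in the entry belonging to a nonzero $\lambda_i$. This gives
\[
\theta\,\E[\Phi(u)\mid\lambda]=\E\bigl[q_i\bigl(\theta\fa\,\Phi(u)+(u-\lambda_i)\Phi'(u)\bigr)\mid\lambda\bigr].
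\]
Therefore $F=\E_\ell[q_{k_i}\one\,(\fa+(1-\ell^{-1})(u-\lambda_{k_i}))]$. Eliminate $u$ and apply $x_i\partial_{x_i}$, which replaces $\lambda_{k_i}$ by $x_i$. This is the second equation.
\end{proof}

\section{Asymptotic analysis of the distribution functions}\label{sec:an}
\subsection{One step in the dimension}\label{sec:step}
We scale \eqref{system} at the midpoint of the step. Let $\cN=y(1-y)\partial_y$ on $0<y<1$.

\emph{Soft edge.} Put $A=\fa'-\frac12$ and $B=\fb'$. Here and in Section \ref{sec:sym}, compute \eqref{scal} from $(A,B)$ instead of $(n',p')$. With $\rho=\sqrt B/(\sqrt A+\sqrt B)$ and $\bar\rho=1-\rho$, we have
\[
A^{-1}=\rho^2\ep^3,\qquad x_i=e+\sigma t_i=A\bar\rho^{-2}E_i,\qquad E_i=1+\rho\bar\rho\ep^2t_i .
\]
Substitute $\ell^{-1}=1+\bar\rho w$, $w=y/(1-y)$ and $\Theta_i=(1-\ell)G_i$. Then $(\ell-1)\ell\partial_\ell=w\partial_w=\cN$. Note that $\fa=A+\frac1{2\theta}$ and $\fa-\fb=A-B+\frac12$. After multiplying its second equation by $\bar\rho/A$, the system \eqref{system} becomes $\cN F=\sum\Theta_i$ and
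\begin{equation}\label{wform}
\rho\ep E_iD_iF=\Bigl[E_iw+\Bigl(1+\frac{\cN+1/2}{\theta A}\Bigr)w^{-1}+2+\rho\ep^2t_i+\frac{\bar\rho}A\Bigl(\frac{\cN}\theta+\frac12\Bigr)\Bigr]\Theta_i .
\end{equation}
With $\Theta_i=y(1-y)H_i$, this reads
\begin{equation}\label{yform}
\partial_yF=\sum_iH_i,\qquad H_i=\mathcal P_iF-\mathcal Q_iH_i,
\end{equation}
where $\mathcal P_i=\rho\ep E_iD_i$ and, with products understood as compositions,
\[
\mathcal Q_i=\rho\ep^2t_i\,y(1-\rho y)+\rho^2\ep^3\Bigl[\frac{\cN+1/2}\theta\,(1-y)^2+\bar\rho\Bigl(\frac\cN\theta+\frac12\Bigr)y(1-y)\Bigr].
\]

\emph{Hard edge.} Take $\fa=n$ and $\theta(p-n+1)=\alpha+1$. Put $A=N-\frac12=\ep^{-1}$, $x_i=\ep t_i/4$, $\ell^{-1}=1-y$ and $G_i=-(1-y)H_i$. We obtain \eqref{yform} again, now with
\[
\mathcal P_i=-\ep D_i,\qquad
\mathcal Q_i=\ep\Bigl[\Bigl(\frac\alpha\theta-1\Bigr)\Bigl(y-\frac12\Bigr)+\frac\cN\theta\Bigr]-\frac{\ep^2t_i}4\,y(1-y).
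\]
In this case we set $\rho=1$.

Given $F|_{y=0}$, the system \eqref{yform} has a unique formal solution in powers of $\ep$, and its coefficients are polynomials in $y$. It defines a series $S$ by $F|_{y=1}=SF|_{y=0}$, and $S-1$ is admissible.

The derivative in $A$ at fixed $x$ (and $B$) is $\partial_A=\partial_A^0-Z$, where $\partial^0_A$ acts on $\ep,\rho$ and $Z$ acts on $t$. Direct differentiation gives
\begin{align*}
\text{soft edge:}\quad&\partial_A^0=-\rho^3\ep^3\bigl(\tfrac13\ep\partial_\ep+\tfrac12\bar\rho\partial_\rho\bigr),
&Z&=\sum_i\bigl[\rho\ep+\rho^2\ep^3\bigl(\tfrac12-\tfrac23\rho\bigr)t_i\bigr]D_i,\\
\text{hard edge:}\quad&\partial_A^0=-\ep^2\partial_\ep,&Z&=-\ep\sum_iD_i .
\end{align*}
The passage from the scaling at $A\pm\frac12$ to the scaling at $A$ is an affine substitution. Its series $U_\pm$ is given by $\exp(\pm\partial_A/2)=U_\pm\exp(\pm\partial_A^0/2)$.

\begin{lemma}\label{step}
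Let $F_+$ and $F_-$ be the distribution functions of the larger and the smaller ensemble, each in its own scaling. Then $T=A(U_+^{-1}S^{-1}U_--1)$ is admissible, with coefficients polynomial in $\rho$, and $A(F_+-F_-)\sim TF_-$.
\end{lemma}
\begin{proof}
The $H_i$ have a common sign, their sum is $\partial_yF$, and $0\le F\le1$. Hence, for each polynomial $\pi(y)$, the integral $(H_i,\pi)=\int_0^1H_i\pi\ud y$ is a function of $t$ bounded by $\sup_{[0,1]}|\pi|$. From \eqref{yform},
\[
(F,\pi)=\Pi(0)F|_{y=0}+\sum_i(H_i,\Pi),\qquad (H_i,\pi)=\mathcal P_i(F,\pi)-(H_i,\mathcal Q_i^*\pi),
\]
where $\Pi(y)=\int_y^1\pi$. There are no boundary terms, because the coefficient of $\partial_y$ in $\mathcal Q_i$ vanishes at $0$ and $1$: insert a cutoff and use dominated convergence.

Start from $F|_{y=1}=F|_{y=0}+\sum(H_i,1)$ and iterate these two relations. Each use of the second gains a factor $\rho\ep$ or $\rho\ep D_i$. The formal solution obeys the same relations. Thus $U_-F_-=SU_+F_+$ holds, after truncation at a high order, up to terms $\rho^2\ep^jD^\gamma g$ with $j\ge\max(M+3,|\gamma|)$ and $|g|\le C\langle t\rangle^C$. Here we use that all coefficients of $S$ and $U_\pm$ beyond order $\ep$ are divisible by $\rho^2$. Multiplied by $A$, these errors lie in $\cR_M$.

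It remains to show that $T$ is admissible. Let $\mathfrak A$ be the algebra of series $\sum_{j\ge0}\ep^jT_j$ in which $T_j$ has order at most $j$ and coefficients polynomial in $t$ and $\rho$. We work modulo the ideal $A^{-1}\mathfrak A$. Since $\partial^0_A$ maps $\mathfrak A$ into this ideal, $U_\pm\equiv\exp(\mp Z/2)$. At the hard edge \eqref{yform} reduces to $\partial_yF=ZF$. At the soft edge it reduces to
\[
\partial_yF=\sum_i\bigl[\rho\ep+\rho^2\ep^3\bigl(\bar\rho-y(1-\rho y)\bigr)t_i\bigr]D_iF .
\]
The operators on the right, for different $y$, commute modulo the ideal, and their integral over $y$ is $Z$. In both cases $S\equiv\exp Z$, so $U_+^{-1}S^{-1}U_-\equiv1$. Hence $T\in\mathfrak A$. Its coefficients lie in the algebra without unit generated by the $t_i^lD_i$, so it is admissible.
\end{proof}

\subsection{A symmetry of the step}\label{sec:sym}
\begin{lemma}\label{sym}
At the hard edge, $S(-\ep)=S(\ep)^{-1}$. The same holds at the soft edge if $r=1$ or $\rho=1$.
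\end{lemma}
\begin{proof}
At the hard edge, \eqref{yform} is invariant under $(y,\ep,H_i)\mapsto(1-y,-\ep,-H_i)$.

At the soft edge, in the two stated cases, all $E_i$ equal one function $E$. Let $\Gamma(z)$ be the series in $\ep$, with coefficients polynomial in $z$, determined by
\[
\Gamma(0)=1,\qquad \Bigl(1+\frac{z+1/2}{\theta A}\Bigr)\Gamma(z+1)=E\,\Gamma(z).
\]
It is found by taking logarithms and summing polynomials. Put $F=\Gamma(\cN)\tilde F$ and $\Theta_i=\Gamma(\cN)\tilde\Theta_i$. We have $\cN w=w(\cN+1)$ and $\rho\ep E\,\partial_t\log\Gamma(z)=\bar\rho z/A$. So $(\tilde F,\tilde\Theta_i)$ solves \eqref{wform} with the bracket replaced by
\[
Ew^{-1}+\Bigl(1+\frac{\cN-1/2}{\theta A}\Bigr)w+2+\rho\ep^2t_i+\frac{\bar\rho}A\Bigl(\frac\cN\theta-\frac12\Bigr).
\]
The map $(y,\ep,\tilde\Theta_i)\mapsto(1-y,-\ep,-\tilde\Theta_i)$ inverts $w$ and changes the signs of $\cN$ and $A$. It therefore restores the original system. Finally, $\tilde F=F$ at $y=0$ and $y=1$, because $\cN$ maps polynomials to multiples of $y(1-y)$.
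\end{proof}

\subsection{Summation of the steps}
\begin{proposition}\label{sum}
Let $F$ be the joint distribution function of $L(n,p)$ in the scaling \eqref{scal}, and let $\rho=\sqrt{p'}/(\sqrt{n'}+\sqrt{p'})$. Uniformly in $n-1<p\le\infty$,
\begin{equation}\label{weak}
F\sim\Bigl(1+\sum_{j\ge1}\ep^jP_j\Bigr)F_\bk,\qquad P_j\in\cD_j,
\end{equation}
where $P_j$ has coefficients in $\mathbb Q[t,\tau,1/\beta]$. The odd terms vanish if $r=1$ or $p=\infty$. At the hard edge, \eqref{weak} holds for the points $4N\lambda_k$ with $\ep=1/N$, and the odd terms vanish.
\end{proposition}
\begin{proof}
Put $\nabla_1F=n'(F_{n+1,p}-F_{n,p})$ for $p>n$, and $\nabla_2F=p'(F_{n,p+1}-F_{n,p})$. Re-expand the midpoint parameters in Lemma \ref{step} by Taylor's formula, using the expression for $\partial_A^0$. This gives $\nabla_iF\sim T^{(i)}F$, where the $T^{(i)}$ are admissible and $T^{(2)}(\rho)=T^{(1)}(1-\rho)$. In the same way, each $\nabla_i$ acts on series in $\ep$ with coefficients polynomial in $\rho$. The operator $\nabla_1+\nabla_2$ multiplies a leading term of order $\ep^j$ by $-j/3$.

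We construct the $P_j$ by induction, so that $R_M=F-F_\bk-\sum_{1\le j<M}\ep^jP_jF_\bk$ satisfies
\begin{equation}\label{ind}
\nabla_1R_M,\ \nabla_2R_M\in\cR_M .
\end{equation}
This holds for $M=1$. Assume it for some $M$, and sum the increments along the path $(n,p)\to(n,p+1)\to(n+1,p+1)\to\cdots$. On this path $F\to F_\bk$ weakly, by \cite[Theorem 1.4]{RRV}. Since $\sum_{l\ge n}l^{-1-j/3}\le C\ep^j$ for $j\ge1$, we get $R_M\in\cR_M$. Inserting this into $\nabla_iF\sim T^{(i)}F$ gives
\[
\nabla_iR_M=\sum_{j=1}^M\ep^jB^{(i)}_j(\rho)F_\bk\mod\cR_{M+1},\qquad B_j^{(i)}\in\cD_j .
\]
Test against a smooth function and let $n\to\infty$ along rays. By \eqref{ind}, the terms with $j<M$ vanish for $\frac12<\rho<1$, hence for all $\rho$.

The increments of $R_M$ add up to zero around each lattice rectangle in $\{p>n\}$. Dilating the rectangles to infinity shows that the distribution-valued form
\[
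\ep^M\Bigl(B_M^{(1)}F_\bk\,\frac{\mathrm dn'}{n'}+B_M^{(2)}F_\bk\,\frac{\mathrm dp'}{p'}\Bigr)
\]
is closed. It is homogeneous of degree $-M/3$. By Euler's formula it is the differential of $\ep^MP_MF_\bk$, where
\begin{equation}\label{rec}
P_M=-\frac3M\bigl(B_M^{(1)}+B_M^{(2)}\bigr).
\end{equation}
This proves \eqref{ind} for $M+1$.

The recursion is rational and polynomial in $1/\beta$. It is also symmetric under $\rho\mapsto1-\rho$, so $P_M$ is a polynomial in $\tau=4\rho\bar\rho$. For fixed $n$ and $p\to\infty$, the points $(\lambda_j-p)/\sqrt p$ converge in law to the Gaussian ensemble. The case $p=\infty$ follows by weak-$*$ compactness of the functions $g_\gamma$.

The formal series $\mathcal F$ on the right of \eqref{weak} solves $\nabla_i\mathcal F=T^{(i)}\mathcal F$. Equivalently, for each of the two steps,
\[
\exp(-\partial_A/2)\mathcal F=S\exp(\partial_A/2)\mathcal F .
\]
By the action of $\nabla_1+\nabla_2$ on leading terms, a solution is determined by its constant term. Now $\partial_A$ is odd in $\ep$. If $r=1$, Lemma \ref{sym} shows that $\mathcal F(-\ep)$ is also a solution, so $\mathcal F$ is even. For general $r$, the first equation restricts to $\rho=1$ and determines $\mathcal F$ there, with the same conclusion.

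At the hard edge there is a single difference operator, $N(F_{n+1}-F_n)$, which multiplies a leading term of order $\ep^j$ by $-j$. The same argument applies, with \cite{RR} in place of \cite{RRV}, and no closedness is needed.
\end{proof}

\subsection{Deformation of the potential}
\begin{proposition}\label{deform}
Let $V$ satisfy Assumption \ref{AV} or \ref{AQ} on a compact neighborhood $J$ of $[a,b]$ on which it is smooth, and let $W\in C^\infty(J)$. Restrict the ensemble to $J^n$ and multiply its density by $\exp(-\sum W(\lambda_j))$. Then $F_{n,\bk}$ satisfies \eqref{weak}, with $\ep=n^{-1/3}$ or $\ep=n^{-1}$. The coefficients are continuous polynomial functionals of $W$. The constants in each remainder are polynomially bounded in some norm $\|W\|_{C^K}$. At the soft edge with $\beta=2$ and $W=0$, the odd terms vanish.
\end{proposition}
\begin{proof}
We may assume $|W|\le n^{1/10}$, since otherwise the remainder bounds are trivial. Let $V_0$ be the quadratic potential, or at the hard edge the linear one, with support $[a,b]$. Interpolate by $V_s=(1-s)V_0+sV$ and $sW$, $0\le s\le1$. The equilibrium measure $\mu=\mu_s$ is affine in $s$, so the assumptions hold uniformly. At $s=0$ the claim follows from Proposition \ref{sum}, Lemma \ref{conc} and an affine substitution. At the soft edge with $\beta=2$, no substitution is needed.

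\emph{Step 1: the loop equation.} Put
\[
\Xi\psi=V_s'\psi-2\int\psi^{[1]}(\cdot,y)\ud\mu(y),\qquad \omega\psi=(1-\theta)\psi'+\alpha\psi/x-sW'\psi,
\]
with $\alpha=0$ in the case \eqref{G}. The equilibrium condition gives
\begin{equation}\label{loop}
I_\psi=-n\theta\,\nu(\Xi\psi)+\theta\,\nu^{\otimes2}(\psi^{[1]})+\nu(\omega\psi)+n\mu(\omega\psi).
\end{equation}
On $[a,b]$ one has $\Xi\psi(x)=2\,\mathrm{p.v.}\!\int\psi(y)(x-y)^{-1}\ud\mu(y)$. By Tricomi's formula, $\Xi\psi=g+\mathrm{const}$ is solved there by
\[
\psi(x)=\frac{\sqrt{(b-x)(x-a)}}{2\pi^2\mu'(x)}\int_a^b\frac{g^{[1]}(x,y)\ud y}{\sqrt{(b-y)(y-a)}} .
\]
This function is smooth and vanishes at a hard edge.

Extend $\psi$ past the soft endpoints by a continuous linear extension operator. The error in the equation is then flat at those endpoints. On functions vanishing on $[a,b]$, the operator $\Xi$ is multiplication by $U'$. Moreover $|U'|\asymp\operatorname{dist}(\cdot,[a,b])^{1/2}$ nearby, and the derivatives of $U'$ blow up at most polynomially. Dividing the error by $U'$ therefore gives a smooth correction. After a cutoff we obtain a continuous linear map $g\mapsto\psi$ on $C^\infty(J)$ that solves the equation on a fixed neighborhood of $[a,b]$; compare \cite{BFG}. By Lemma \ref{conc}, points outside that neighborhood cause only exponentially small errors.

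\emph{Step 2: elimination of $\nu$.} Let $D_i$ temporarily denote $\partial_{x_i}$ or $x_i\partial_{x_i}$. Consider terms
\begin{equation}\label{term}
n^{-j}\,\E\bigl[(D^\gamma\one)\,\nu^{\otimes d}(g)\bigr],\qquad |\gamma|\le l\le j,
\end{equation}
where $g$ is smooth in its $d$ arguments and in the parameters $x_i$ for which $\gamma_i>0$. If $d\ge1$, invert $\Xi$ in the first argument and use \eqref{ibp} and \eqref{loop}. (This is immediate for product functions and extends by density.) Note that $\nu(1)=0$ and $X_\psi\nu(f)=n\mu(\psi f')+\nu(\psi f')$. So \eqref{term} becomes a finite sum of terms of the same kind, in which $(j,l,d)$ changes by one of
\[
(1,1,-1),\quad(0,0,-2),\quad(1,0,-1),\quad(1,0,1),\quad(1,0,0),\quad(0,0,-1).
\]
The first change comes from $L_\psi$, the next two from $X_\psi$, and the last three from \eqref{loop}.

Each change increases $j-l-\frac23d$ by at least $\frac13$. By \eqref{energy}, $\nu^{\otimes d}(g)=O(n^{2d/3})$ on the good event. In the rescaled variables $n^{-1}D_i$ becomes a multiple of $\ep D_i$, so \eqref{term} lies in $n^{-(j-l-2d/3)}\cR_0$. After finitely many rounds, all terms with $d\ge1$ therefore lie in $\cR_M$.

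The terms with $\gamma=0$ are generated by the same rules as the expansion of $\E\,\nu^{\otimes d}(g)$, so they cancel in a covariance. With $F_s=\E\one$, we obtain
\begin{equation}\label{cov}
\operatorname{Cov}\bigl(\one,\nu^{\otimes d}(g)\bigr)\sim\sum_{j\ge1}n^{-j}\sum_{1\le|\gamma|\le j}c_{j\gamma}(s,x)D^\gamma F_s ,
\end{equation}
where $c_{j\gamma}$ is smooth in $x$ and involves only the $x_i$ with $\gamma_i>0$. If $\omega=0$, the last two changes do not occur, and $j\equiv d\pmod 2$ in \eqref{cov}.

\emph{Step 3: integration in $s$.} A dot denotes $\partial_s$. On $[a,b]$ we have $\dot V=2\int\log|\cdot-y|\ud\dot\mu(y)+\mathrm{const}$. Hence the smooth function $\psi(x)=\dot\mu([a,x])/\mu'(x)$ solves $\Xi\psi=\dot V+\mathrm{const}$ there. Extend it as in Step 1. By \eqref{ibp} and \eqref{loop}, up to an exponentially small error,
\[
\partial_sF_s=-\operatorname{Cov}\bigl(\one,n\theta\nu(\dot V)+\nu(W)\bigr)
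=L_\psi F_s-\operatorname{Cov}\bigl(\one,\theta\nu^{\otimes2}(\psi^{[1]})+\nu(\omega\psi+W)\bigr).
\]
At the edge $x_*\in\{b,0\}$, the definition of $\kappa_s$ gives $\psi(x)=(\dot\kappa_s/\kappa_s)(x-x_*)+O((x-x_*)^2)$. Pass to the variables $x_i=x_*+\ep^2t_i/\kappa_s$. The linear part of $\psi$ cancels against the derivative of this substitution. Taylor expansion of the rest, and of the coefficients in \eqref{cov}, gives
\[
\partial_sF_s\sim T(s)F_s
\]
with $T(s)$ admissible, uniformly in $s$. The series $T(s)$ is even in $\ep$ if $\omega=0$ and $W=0$. Integrating in $s$ and iterating expresses $F_{s=1}$ as $1+T$ applied to $F_{s=0}$, with $T$ admissible. The function $W$ enters each step linearly, which gives the stated dependence on $W$.
\end{proof}

For $r=1$, the coefficient of $\ep$ in each series above is a constant multiple of $D$. The same is therefore true of $P_1$.

\subsection{Bounds on derivatives}
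Let $\xi_j$ be the rescaled points. For $T\ge1$, let $N_T$ count those above $-T$ at the soft edge, or below $T$ at the hard edge.

\begin{lemma}\label{deriv}
Consider any ensemble of Section 2, with $p<\infty$ in the case of $L(n,p)$, and suppose that \eqref{weak} holds for $r=1$. Then for every $K$ and for $T=O(n^{1/6})$,
\begin{equation}\label{count}
\PP(N_T\ge k)\le CT^Ck^{-K}.
\end{equation}
The limit process satisfies this bound for all $T$. Moreover, \eqref{apriori} holds for every $r$.
\end{lemma}
\begin{proof}
For a Laguerre ensemble with $n=k-1$ points, the distribution function of $\lambda_k$ is constant. Admissible series annihilate constants. The inverse of \eqref{weak} thus shows that $F_k$ differs from this constant by an element of every $\cR_M$. Testing against a bump function and using monotonicity gives \eqref{count} for the limit; for $T\ge k^{1/6}$ the bound is trivial. Testing \eqref{weak} in the same way gives \eqref{count} for the ensemble, since only $k\le n$ matters.

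Next we claim that, outside an event of probability smaller than any power of $1/n$,
\begin{equation}\label{far}
\sum_j\langle\xi_j\rangle^{-2}\le Cn^{3/5}.
\end{equation}
For \eqref{G} and \eqref{L}, apply \eqref{energy} to a bump at the edge of radius $n^{-1/3}$ or $n^{-1}$, respectively. It covers $O(n^{7/12})$ points, and all other points have $|\xi_j|\ge cn^{1/3}$.

For the soft edge of $L(n,p)$, the $\sqrt{\lambda_j}$ are the singular values of a bidiagonal matrix with independent entries $\chi_{\beta(p-j+1)}/\sqrt\beta$ and $\chi_{\beta(n-j)}/\sqrt\beta$ \cite{DE}. Delete its first $\lceil n^{3/5}\rceil$ columns. With the required probability, the remaining matrix has norm at most $\sqrt p+(n-n^{3/5})^{1/2}+2\log n$. So all but $\lceil n^{3/5}\rceil$ points have $\xi_j\le-cn^{4/15}$. This proves \eqref{far}.

Now use \eqref{ibp} in the variables $\xi_j$. Take test functions supported in $[-T,T]$ whose derivatives are $O(T^C)$. On that interval $v'=O(n^{1/3})$ and the higher derivatives of $v$ are bounded. The only exception is the term $-\alpha\log\xi$ at the hard edge, which is harmless because the test functions vanish at $0$. Differentiation gives
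\[
X_\phi I_\psi=I_{\phi\psi'}-\theta\sum_{i\ne j}(\phi^{[1]}\psi^{[1]})(\xi_i,\xi_j)-\sum_j(\phi'\psi'+v''\phi\psi)(\xi_j).
\]
We have $X_\phi\psi^{[1]}=(\phi\psi')^{[1]}-\phi^{[1]}\psi^{[1]}$, so further operators $X$ leave at least two divided differences in each term of the double sum. Both sums, and all their $X$-derivatives, are therefore at most $CT^CN_T\sum_j\langle\xi_j\rangle^{-2}$. By \eqref{count} and \eqref{far}, this is $O(T^Cn^{3/5})$ in every $L^q$.

The first identity in \eqref{ibp}, with $Y=I_\psi^{2q-1}$, and H\"older's inequality give
\[
\|I_\psi\|_{2q}^2\le(2q-1)\|X_\psi I_\psi\|_q\le C\|I_{\psi\psi'}\|_{2q}+CT^Cn^{3/5}.
\]
Starting from the trivial bound $O(T^Cn^2)$, three applications yield $\|I_\psi\|_{2q}=O(T^Cn^{3/10})$. Every $X$-derivative of $I_\psi$ is then $O(T^Cn^{3/5})$ in $L^q$. Consequently
\[
|L_{\psi_1}\cdots L_{\psi_l}\E\one|\le\E\bigl|(X_{\psi_1}+I_{\psi_1})\cdots(X_{\psi_l}+I_{\psi_l})1\bigr|\le CT^Cn^{3l/10}.
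\]
Near a point $t$ with distinct coordinates, each $D_i$ equals $L_\psi$ for such a test function with $T\asymp\langle t\rangle$. For $r=1$ this is uniform in $t$, also as $t\to0$ at the hard edge. Since $n^{3/10}\le C\ep^{-0.9}$, we obtain \eqref{apriori}.
\end{proof}

\section{Proofs of main results}\label{sec:proof}
We use the interpolation inequality
\begin{equation}\label{interp}
\|g\|_{C^l}\le C\|g\|_{C^0}^{1/2}\|g\|_{C^{2l}}^{1/2}
\end{equation}
on unit intervals. We also use that both tails of the Tracy--Widom law decay faster than any exponential \cite[Theorem 1.3]{RRV}.

\subsection{Proof of Theorem \ref{soft}}
Lemma \ref{conc} and Proposition \ref{deform} give \eqref{weak}, including the claim for $\beta=2$. Lemmas \ref{deriv} and \ref{upgrade} turn it into \eqref{strong}. It remains to treat the tails when $r=1$.

Since $1-F_k\le1-F_1$, \eqref{interp} shows that all derivatives of $F_k$ decay faster than any exponential as $t\to\infty$, uniformly in $k$. Taking one extra term in \eqref{strong}, we get \eqref{softexp} uniformly on $[t_0,\log n]$. In particular $1-F_{n,k}(\log n)=O(n^{-(m+1)/3})$, and monotonicity extends the estimate to $t>\log n$. For $k=1$ the left tail is treated in the same way. \qed

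\subsection{Proof of Theorem \ref{classical}}
It suffices to treat $p<\infty$, since uniform bounds on all derivatives pass to the limit. Proposition \ref{sum} and Lemmas \ref{deriv} and \ref{upgrade} give \eqref{strong} for $|t|\le n^{1/6}$.

The sum of the points is a gamma variable of shape $\theta np$. A dilation therefore shows that $(x\partial_x)^l\PP(\lambda_k\le x)=O((np)^{l/2})$. So the $l$th derivative in $t$ is $O(\ep^{-l})$ for $t\ge0$, and \eqref{strong} extends trivially to $t>n^{1/6}$.

We claim that $\PP(\lambda_1>e+\sigma t)\le C\exp(-Kt)$ for every $K$. If $\theta(p-n+1)\ge1$, the density of the ordered points is log-concave. By Pr\'ekopa's theorem, so is this tail function. It converges to $1-F_1$, uniformly in $p$, and comparing its values at $0$ and at one large fixed $t$ proves the claim. Otherwise, increase $p$ by $\lceil1/\theta\rceil$. This increases $\lambda_1$ by the interlacing in Proposition \ref{rank}, and changes $e$ and $\sigma$ by $o(\sigma)$.

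Together with \eqref{count} and \eqref{interp}, this shows that the derivatives of $F_k$, and hence all remainders, are $O(k^{-K}\exp(-Kt))$ on $[t_0,\infty)$ for every $K$. Apply \eqref{interp} to the remainder of order $\ep^{4m+4}$, using this bound and \eqref{strong}. This gives \eqref{clexp} with all its derivatives.

To compute the first term, put $f=y(1-\rho y)$ and write \eqref{yform} as $\partial_yF=\mathcal A(y)F$. Iteration gives
\[
\mathcal A=\rho\ep\,\partial_t+\rho^2\ep^3(\bar\rho-f)\,t\partial_t+\ep^4c(y)\partial_t
-\ep^5\Bigl[\rho^3f(\bar\rho-f)\,t^2\partial_t+\frac{\rho^4}\theta(1-y)^2f\,\partial_t^2\Bigr]+O(\ep^6)
\]
for a polynomial $c$. By Lemma \ref{sym}, $\log S$ is odd in $\ep$, and commutators contribute nothing at order $\ep^5$. Hence $\log S=Z-\rho^2\ep^5T_2+O(\ep^7)$, where
\[
T_2(\rho)=\rho\Bigl(\frac16-\frac\rho3+\frac{2\rho^2}{15}\Bigr)t^2\partial_t+\frac{\rho^2}\theta\Bigl(\frac1{12}-\frac\rho{30}\Bigr)\partial_t^2 .
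\]
Also $U_\pm=\exp(\mp Z/2-\partial_A^0Z/8)+O(\ep^6)$, so $T=\ep^2T_2+O(\ep^3)$ in Lemma \ref{step}. By \eqref{rec}, $P_2=-\frac32(T_2(\rho)+T_2(\bar\rho))$, which is \eqref{first}. \qed

\subsection{Proof of Theorem \ref{multi}}
We use an effective one-cut potential, as in \cite{Sh}. Let $J$ be a compact neighborhood of the last interval and $J_0$ a disjoint one of the other intervals. Put $m_1=\mu(J)$. By Lemma \ref{conc} we may assume that all points lie in $J\cup J_0$, and that the number $n_1$ of points in $J$ satisfies $|n_1-nm_1|\le n^{2/3}$.

Condition on the points in $J_0$. The other points form the ensemble of Proposition \ref{deform} with $n_1$ points, with potential $V_1$ and perturbation $W$ given by
\[
m_1V_1(x)=V(x)-2\int_{J_0}\log|x-y|\ud\mu(y),\qquad W(x)=-\theta\,\nu(J)V_1(x)-\beta\int_{J_0}\log|x-y|\ud\nu(y).
\]
Its natural edge variable is $(1+\nu(J)/(nm_1))^{2/3}t$. Expand this substitution, and the powers of $n_1$, in $\nu(J)/n$. We obtain a conditional expansion \eqref{weak} whose coefficients and remainder constants are polynomially bounded in $|\nu(J)|$ and the norms $\|W\|_{C^K}$.

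By Shcherbina's theorem \cite[Theorem 2]{Sh}, under our hypotheses $\E\exp\nu(g)$ is bounded in $n$ for each real smooth compactly supported $g$. By the uniform boundedness principle, every moment of $\nu(g)$ is bounded on bounded sets of test functions. Sobolev's inequality then bounds all moments of $\|W\|_{C^K}$, and those of $\nu(J)$ are bounded too.

Taking expectations gives \eqref{weak} with bounded $P_{j,n}$. The proof concludes as for Theorem \ref{soft}. \qed

\subsection{Proof of Theorem \ref{hard}}
Both expansions follow from Propositions \ref{sum} and \ref{deform} and Lemmas \ref{conc}, \ref{deriv} and \ref{upgrade}. For the explicit term, put $c=\alpha/\theta-1$. For $r=1$, \eqref{yform} reads $\partial_yF=\mathcal AF$ with
\[
\mathcal A=-\ep D+\ep^2c\bigl(y-\tfrac12\bigr)D-\ep^3\Bigl[c^2\bigl(y-\tfrac12\bigr)^2D+y(1-y)\Bigl(\frac{cD+D^2}\theta+\frac{tD}4\Bigr)\Bigr]+O(\ep^4).
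\]
Since $U_\pm=(1\pm\ep/2)^D$, we find
\[
U_-^{-1}SU_+=1+\ep^3\Bigl[\frac{1-c^2}{12}D-\frac{cD+D^2}{6\theta}-\frac{tD}{24}\Bigr]+O(\ep^4).
\]
On the other hand, $F_--F_+=2\ep^3P_2F_k+O(\ep^4)$. So $P_2$ is half of the bracket, which is \eqref{firsthard}. \qed

\subsection{Proof of Corollary \ref{corr}}
Let $\partial=\partial_{t_1}\cdots\partial_{t_r}$. On $\Omega$ the correlation function is $\sum_\bk\partial F_{n,\bk}$, a sum of at most $n^r$ nonzero terms. For $P\in\cD_j$ we have $\partial P=\tilde P\partial$, where $\tilde P$ has polynomial coefficients; it suffices to check this on the generators.

Near $\Omega$, the nonnegative function $\partial F_\bk$ has mass $O(|\bk|^{-K})$ for every $K$, by \eqref{count}. Its derivatives are bounded uniformly in $\bk$, so by interpolation they are also $O(|\bk|^{-K})$ for every $K$. We may therefore sum the differentiated expansions over $\bk\in\{1,\dots,n\}^r$ and extend the sums of the limiting terms to all $\bk$. The factor $n^r$ in the error is absorbed by first expanding to a higher order. \qed

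\end{document}
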